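\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{ques}[lemm]{Question}
\newtheorem{known}[lemm]{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Fat}{\mathrm{Fat}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\id}{\mathrm{id}}

\title[Wandering Fatou components on rational surfaces]{Wandering Fatou components for automorphisms of rational surfaces fixing a conic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct automorphisms of smooth projective rational surfaces, of positive entropy, that have a wandering Fatou component, and others that have infinitely many attracting cycles. The analogue of Sullivan's theorem is therefore false for automorphisms of compact complex surfaces.

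The examples come from an approximation theorem: every diffeomorphism of the $2$-sphere is a $C^\infty$ limit of diffeomorphisms that extend to biregular automorphisms of projective rational surfaces. The automorphisms used are products of commutators of birational maps fixing a conic pointwise.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic self-map of a compact complex manifold. Its \emph{Fatou set} $\Fat^+(f)$ is the largest open set on which the iterates $(f^n)_{n\ge 0}$ form a normal family. A connected component of this set is \emph{wandering} if its successive images lie in pairwise distinct components. For an automorphism, one also considers the \emph{two-sided Fatou set}
$$\Fat(f)=\Fat^+(f)\cap \Fat^+(f^{-1}).$$

A rational map of $\p^1$ has finitely many attracting cycles (Fatou, Julia) and no wandering component (Sullivan \cite{Sul}). In two variables, Buzzard \cite{Buz} found endomorphisms of $\p^2$ and polynomial automorphisms of $\C^2$ with infinitely many attracting cycles. Wandering components were found for endomorphisms of $\p^2$ by Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR}, and for polynomial automorphisms of $\C^2$ by Berger and Biebler \cite{BB}. None of these maps is birationally conjugate to an automorphism of a compact surface: their dynamical degree is an integer $\ge 2$, whereas that of an automorphism is an algebraic unit. For automorphisms of compact surfaces (see \cite{Can14} for a survey), both problems have, to our knowledge, remained open.

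\begin{ques}\label{Q:main}
Can an automorphism of positive entropy of a compact complex surface have a wandering Fatou component? Can it have infinitely many attracting cycles?
\end{ques}

Such a surface has to be rational. Indeed, by \cite{Can99} it is otherwise bimeromorphic to a torus, a K3 surface or an Enriques surface. It then carries a finite invariant measure of full support, and Poincar\'e recurrence excludes both phenomena. Among the Fatou components known so far are rotation domains and attracting basins on rational surfaces \cite{McM,BK09,BK12}, and the Herman rings recently found by Cao \cite{Cao} on projective K3 surfaces. All of them are periodic.

The methods of \cite{Buz,BB} need families of dissipative maps with prescribed bifurcations. These are easy to find among polynomial maps. For a birational map of a surface, however, lifting to an automorphism is a strong condition on the orbits of the base-points, and a perturbation usually destroys it. Continuous families of automorphisms do exist \cite{BK10,Bla13,Les}, but they come from special constructions.

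We answer both parts of Question~\ref{Q:main} positively, by showing that automorphisms of rational surfaces can imitate any smooth dynamics on the sphere. Our starting point is an idea of Blanc \cite{Bla13} (see also \cite{Bla08}). If several involutions fix the same hypersurface pointwise and have their base-points on it, then each of them survives the blow-ups required by the others, so they lift together. We apply this to maps of infinite order. Such a map need not lift to an automorphism, but it lifts to an isomorphism between two of the following surfaces, and the difference between source and target cancels in a commutator.

\begin{defi}\label{D:YD}
Let $Y$ be a smooth complex surface, $C\subset Y$ a smooth closed curve, and $D$ an effective divisor on $C$ with finite support. We define a surface $Y_D\to Y$ containing $C$ by induction: $Y_0=Y$, and $Y_{D+c}$ is the blow-up of $Y_D$ at the point $c\in C$, the curve $C$ being identified with its strict transform.
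\end{defi}

The result does not depend on the order of the points. Let $Q\subset \p^3$ be the quadric $x_1^2+x_2^2+x_3^2=w^2$, whose real locus is the unit sphere $S^2$, and let $C\subset Q$ be the conic $w=0$, which has no real point. We write $\Diff^+(S^2)$ for the group of orientation-preserving $C^\infty$ diffeomorphisms. Spaces of smooth maps always carry the $C^\infty$ topology.

\begin{theo}\label{T:dense}
There exist a blow-up $Y\to Q$ of six pairs of conjugate non-real points of $Q\setminus C$, and a group $G\subset \Bir(Q)$ of maps defined over $\R$, such that:
\begin{enumerate}
\item Every finitely generated subgroup of $G$ lifts to a group of automorphisms of $Y_D$ fixing $C$ pointwise, for some real effective divisor $D$ on $C$.
\item The group $G$ acts on $S^2$ by real analytic diffeomorphisms, and is dense in $\Diff^+(S^2)$.
\item If $B\subset \R^d$ is a closed ball centred at $0$, every smooth family $(F_p)_{p\in B}$ in $\Diff^+(S^2)$ is a limit, on $B\times S^2$, of real analytic families $(g_p)_{p\in \R^d}$ of elements of $G$.
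\end{enumerate}
\end{theo}

\begin{coro}\label{C:approx}
Let $F_1,\dots,F_k$ be diffeomorphisms of $S^2$. There exist a smooth real projective surface $X$, obtained from $Q$ by blowing up non-real points, and real automorphisms $f_1,\dots,f_k$ of $X$ whose restrictions to $X(\R)=S^2$ are as close as we wish to $F_1,\dots,F_k$.
\end{coro}

\begin{rema}
Koll\'ar and Mangolte \cite{KM} proved that birational maps without \emph{real} base-point are dense in $\Diff(S^2)$, and likewise for all real rational surfaces. Their maps are allowed to have complex base-points. The automorphisms of Corollary~$\ref{C:approx}$ are biregular on the whole complex surface.
\end{rema}

Part (1) of Theorem~\ref{T:dense} is proved in Section~\ref{S:twists}, and the rest, with the corollary, in Section~\ref{S:sphere}. In Section~\ref{S:examples} we combine it with the theorems of Berger--Biebler and Newhouse on homoclinic tangencies of real surface diffeomorphisms, and settle Question~\ref{Q:main}.

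\begin{theo}\label{T:wander}
There exist smooth complex projective rational surfaces $X,X'$ and automorphisms $f\in \Aut(X)$, $f'\in \Aut(X')$ of positive entropy such that:
\begin{enumerate}
\item Both $\Fat^+(f)$ and $\Fat(f)$ have a wandering connected component.
\item The automorphism $f'$ has infinitely many attracting cycles.
\end{enumerate}
\end{theo}

Since the proof goes through an approximation, it gives no explicit bound on the number of points blown up.

\begin{ques}
How small can the Picard rank of $X$ be in Theorem~$\ref{T:wander}$? Can the pair $(X,f)$ be defined over a number field?
\end{ques}

\section{The twists of the quadric and the lifts of their commutators}\label{S:twists}

\subsection{Maps fixing a curve}
In this subsection, $(Y,C)$ is any pair as in Definition~\ref{D:YD}. We say that a bimeromorphic self-map of $Y$ has \emph{type $(A,A')$}, where $A,A'$ are effective divisors on $C$, if it lifts to an isomorphism $Y_A\to Y_{A'}$ that induces the identity on $C$. We call it \emph{admissible} if it has some type.

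\begin{lemm}\label{L:types}
Let $\varphi$ have type $(A,A')$ and let $\psi$ have type $(B,B')$.
\begin{enumerate}
\item For every effective divisor $E$ on $C$, the map $\varphi$ has type $(A+E,A'+E)$.
\item The map $\varphi^{-1}$ has type $(A',A)$, and $\psi\varphi$ has type $(A+B,A'+B')$.
\end{enumerate}
\end{lemm}
\begin{proof}
The isomorphism $Y_A\to Y_{A'}$ sends each point $c\in C$ to $c$, so it lifts to an isomorphism $Y_{A+c}\to Y_{A'+c}$, which is again the identity on $C$. This is the argument of \cite{Bla13}, and it gives (1) by induction. The assertion on $\varphi^{-1}$ is clear. The one on $\psi\varphi$ follows by composing the isomorphisms $Y_{A+B}\to Y_{A'+B}\to Y_{A'+B'}$ provided by (1).
\end{proof}

\begin{prop}\label{P:comm}
The admissible maps form a group. Every finitely generated subgroup of its derived subgroup lifts to a group of automorphisms of $Y_D$ fixing $C$ pointwise, for all $D$ greater than or equal to some effective divisor $D_0$.
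\end{prop}
\begin{proof}
By Lemma~\ref{L:types}(2), the admissible maps form a group, and those having a type of the form $(D,D)$ form a subgroup. With the notation of the lemma, the commutator $[\varphi,\psi]=\psi^{-1}\varphi^{-1}\psi\varphi$ has type
$$(A+B+A'+B',\ A'+B'+A+B),$$
so this subgroup contains the derived subgroup. If $\varphi_1,\dots,\varphi_k$ have types $(D_1,D_1)$, \dots, $(D_k,D_k)$, then by Lemma~\ref{L:types}(1) they all have type $(D,D)$ as soon as $D\ge D_1+\dots+D_k$.
\end{proof}

\subsection{Twelve points on the quadric}
We return to $C\subset Q$. We write $x=(x_1,x_2,x_3)$, extend the dot and cross products bilinearly to $\C^3$, and take $w=1$ on $S^2$. Put
$$\epsilon_1=(1,1,1),\quad \epsilon_2=(1,-1,-1),\quad \epsilon_3=(-1,1,-1),\quad \epsilon_4=(-1,-1,1),$$
and $\ell_i=2w+\epsilon_i\cdot x$. The four forms $\ell_i$ are linearly independent, and positive on $S^2$: they define a tetrahedron containing the sphere in its interior. As $\sum \ell_i=8w$ and $\sum \ell_i^2=16w^2+4\,x\cdot x$, the equation of $Q$ is
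\begin{equation}\label{E:Q}
16(\ell_1^2+\ell_2^2+\ell_3^2+\ell_4^2)=5(\ell_1+\ell_2+\ell_3+\ell_4)^2.
\end{equation}
From now on, $\{i,j,k,l\}=\{1,2,3,4\}$. By (\ref{E:Q}), the line $\ell_k=\ell_l=0$ meets $Q$ in the set $P_{kl}$ given by
\begin{equation}\label{E:P}
11\ell_i^2-10\ell_i\ell_j+11\ell_j^2=0.
\end{equation}
This is a pair of conjugate non-real points, at which $\ell_i$, $\ell_j$ and $8w=\ell_i+\ell_j$ are non-zero. The union $P$ of the six pairs thus consists of twelve distinct points of $Q\setminus C$. We let $Y\to Q$ be the blow-up of $P$, and view $C$ as a curve on $Y$.

\subsection{The twists}
Fix $i\ne j$, and consider the rational function $t=t_{ij}=\ell_j/\ell_i$ on $Q$. Its fibres are cut by the planes
$$\Pi_\tau\colon\quad n(\tau)\cdot x=2(\tau-1)w,\qquad \text{where } n(\tau)=\epsilon_j-\tau\epsilon_i,$$
and by $\Pi_\infty=\{\ell_i=0\}$. We set
$$q(\tau)=n(\tau)\cdot n(\tau)=3\tau^2+2\tau+3,\qquad m(\tau)=\tau(11\tau^2-10\tau+11),$$
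and denote by $\mathcal{H}$ the real vector space of rational functions
$$h(\tau)=\frac{m(\tau)}{(1+\tau^2)^3}\ g\Big(\frac{1}{1+\tau^2}\Big),\qquad g \text{ a real polynomial}.$$
For $h\in \mathcal{H}$, let $M(\tau)$ be the skew-symmetric matrix of $x\mapsto h(\tau)\,n(\tau)\times x$. We have $\det(I-M)=1+h^2q$. The Cayley transform
$$R=(I-M)^{-1}(I+M)$$
belongs to $\SO_3(\R(\tau))$ and fixes $n$. Hence the \emph{twist}
$$T_{ij,h}\colon (x:w)\dashrightarrow \big(R(t(x:w))\,x:w\big)$$
maps $Q$ to $Q$ and preserves $t$. It is birational, with inverse $T_{ij,-h}$.

Since $1+h^2q$ is finite and positive on $\R$, the twist is a diffeomorphism of $S^2$, which rotates each circle $S^2\cap \Pi_\tau$ about its axis. For the same reason, $(s,x)\mapsto T_{ij,sh}(x)$ is real analytic on $\R\times S^2$. Twists along parallel circles are used in \cite{HM}. Our circles are not parallel, and the factor $m$ forces each twist to fix the base-points of the five other pencils. A similar device appears, for three involutions, in \cite{Les}.

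\begin{prop}\label{P:twist}
For every $h\in \mathcal{H}$, the twist $T=T_{ij,h}$, viewed as a birational map of $Y$, is admissible.
\end{prop}
\begin{proof}
Let $\Sigma\subset \p^1$ be the finite set of poles of $R$. The matrix $M$ vanishes at $\infty$ and at the roots of $m$, so $R=I$ at these four points. A point of $\Sigma$ is either $\pm\sqrt{-1}$ or a zero of $1+h^2q$. It is therefore neither real nor a root of $q$.

The blow-up of $Q$ along $P_{ij}$ is the conic bundle
$$Z=\{(y,\tau)\in Q\times \p^1\mid y\in \Pi_\tau\}\to \p^1.$$

We first describe $T$ over a small disc $\Delta$ centred at a non-real number $\tau_0$ with $q(\tau_0)\ne 0$. Choose isotropic vectors $e_+(\tau),e_-(\tau)$, holomorphic on $\Delta$, orthogonal to $n(\tau)$, and such that $e_+\cdot e_-=1/2$. As $R$ is special orthogonal and fixes $n$, we have $Re_\pm=\lambda^{\pm 1}e_\pm$ for a non-zero meromorphic function $\lambda$ on $\Delta$. Write $x=ae_++be_-+cn$. The plane $\Pi_\tau$ is given by $cq=2(\tau-1)w$, and the conic $Q\cap \Pi_\tau$ by
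$$ab=\rho w^2,\qquad \rho=1-\frac{4(\tau-1)^2}{q}=-\frac{\tau^2-10\tau+1}{q}.$$
The zeros of $\rho$ are real, so $\rho$ does not vanish on $\Delta$. The parametrisation $(a:b:w)=(z^2:\rho:z)$ then identifies the part of $Z$ over $\Delta$ with $\Delta\times \p^1$. In these coordinates, $C$ is the union of the sections $z=0$ and $z=\infty$, and
\begin{equation}\label{E:local}
T(\tau,z)=(\tau,\lambda(\tau)z).
\end{equation}
In particular, $T$ induces the identity on $C$.

Over $\p^1\setminus \Sigma$, both $R$ and its inverse, which is its transpose, are regular. So $T$ is an automorphism of this part of $Z$. The function $t$ is equal to $\infty$ on $P_{ik}\cup P_{il}$, to $0$ on $P_{jk}\cup P_{jl}$, and to a root of $m$ at each point of $P_{kl}$, by (\ref{E:P}). The ten points of $P\setminus P_{ij}$ thus lie in fibres where $R=I$, and are fixed by $T$. Hence $T$ lifts to an automorphism of the part of $Y$ over $\p^1\setminus \Sigma$.

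Now let $\tau_0\in \Sigma$. Over a small disc centred at $\tau_0$ we have $Y=Z$, and (\ref{E:local}) applies. Write $\lambda=(\tau-\tau_0)^r\lambda_0$, where $r\in \mathbb{Z}$ and $\lambda_0$ is holomorphic without zero. The map $(\tau,z)\mapsto (\tau,\lambda_0(\tau)z)$ has type $(0,0)$. The map $(\tau,z)\dashrightarrow (\tau,(\tau-\tau_0)z)$ is an elementary transformation: it is an isomorphism from the blow-up of $c_\infty=(\tau_0,\infty)$ to the blow-up of $c_0=(\tau_0,0)$, and it is the identity on both sections. It thus has type $(c_\infty,c_0)$. By Lemma~\ref{L:types}, over the disc, $T$ has type $(rc_\infty,rc_0)$ if $r\ge 0$, and type $(|r|c_0,|r|c_\infty)$ if $r<0$.

Adding these local types over all $\tau_0\in \Sigma$, we obtain a type for $T$ on $Y$.
\end{proof}

\begin{defi}
We denote by $G\subset\Bir(Q)$ the derived subgroup of the group generated by all the twists $T_{ij,h}$, for $i\ne j$ and $h\in \mathcal{H}$.
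\end{defi}

Propositions~\ref{P:comm} and~\ref{P:twist} give Theorem~\ref{T:dense}(1), where we take $D=D_0+\overline{D_0}$. The surface $Y_D$ is then real, and $Y_D\to Q$ is an isomorphism over a neighbourhood of $S^2$.

\section{The action on the real sphere}\label{S:sphere}

We follow the pattern of Anders\'en--Lempert theory \cite{AL}: density is proved first for vector fields, and then integrated.

\subsection{Vector fields}
For $F\in C^\infty(S^2)$, let $X_F=\nabla F\times x$. This is a vector field on $S^2$, independent of the extension of $F$ used to compute the gradient. If $\omega$ is the usual area form, suitably oriented, then $dF\wedge dF'=X_F(F')\,\omega$. So $\ell_iX_F$ is the Hamiltonian field of $F$ for the area form $\omega_i=\omega/\ell_i$, and the Jacobi identity gives
\begin{equation}\label{E:bracket}
[\ell_iX_F,\ell_iX_{F'}]=\ell_iX_H,\qquad \text{where } H\omega_i=dF\wedge dF'.
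\end{equation}
Since $\nabla t_{ij}=n(t_{ij})/\ell_i$, the infinitesimal twists are
$$V_{ij,h}=\frac{d}{ds}\Big|_{s=0}T_{ij,sh}=2h(t_{ij})\,n(t_{ij})\times x=2h(t_{ij})\,\ell_iX_{t_{ij}}.$$
Let $\mathfrak{g}$ be the real linear span of the brackets of two infinitesimal twists.

\begin{lemm}\label{L:forms}
Fix $i$, and write $t_j,t_k,t_l$ for $t_{ij},t_{ik},t_{il}$. The $2$-forms
$$A_l(t_j,t_k)\,dt_j\wedge dt_k+A_j(t_k,t_l)\,dt_k\wedge dt_l+A_k(t_l,t_j)\,dt_l\wedge dt_j,$$
where $A_j,A_k,A_l$ are real polynomials, are dense in the space of smooth $2$-forms on $S^2$ with integral zero.
\end{lemm}
\begin{proof}
The functions $t_j,t_k,t_l$ are affine coordinates on $\{\ell_i\ne 0\}$. By (\ref{E:Q}), they identify $S^2$ with an ellipsoid, whose equation has the positive definite quadratic part
$$11(t_j^2+t_k^2+t_l^2)-10(t_jt_k+t_kt_l+t_lt_j).$$
In this proof, we use the Euclidean structure for which this ellipsoid is a unit sphere, and write $\nu$ for its area form. The cosine of the angle between two coordinate directions is $-5/11$. Let $r_l$ be the orthogonal reflection of the sphere which reverses the direction of the $t_l$-axis, and define $r_j,r_k$ in the same way.

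Choose orthonormal coordinates $(y_1,y_2,y_3)$ such that $r_l$ changes the sign of $y_3$ and the sphere is $\sum y_\alpha^2=1$. Then $(t_j,t_k)$ is an invertible affine function of $(y_1,y_2)$, and $dt_j\wedge dt_k$ is a non-zero constant multiple of $y_3\nu$. On the sphere, a polynomial which is odd in $y_3$ is the product of $y_3$ with a polynomial in $y_1,y_2$. The forms of the statement therefore include $(\phi-\phi\circ r)\nu$ for every polynomial $\phi$ and every $r\in \{r_j,r_k,r_l\}$.

Let $\mathcal{P}_N$ be the finite-dimensional space of restrictions to the sphere of polynomials of degree $\le N$, with the scalar product of $L^2(\nu)$. An element $\psi\in \mathcal{P}_N$ orthogonal to all the functions $\phi-\phi\circ r$, with $\phi\in \mathcal{P}_N$, is invariant under the three reflections. The angle $\theta$ of the rotations $r_jr_k$ and $r_jr_l$ satisfies
$$2\cos\theta=4(5/11)^2-2=-142/121.$$
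This is not an algebraic integer, so the two rotations have infinite order. Their axes are distinct, because the three coordinate directions are independent. They thus generate a dense subgroup of $\SO_3(\R)$, and $\psi$ is constant.

It follows that the forms of the statement include $\phi\nu$ for every polynomial $\phi$ of mean zero. We conclude by the density of polynomials in $C^\infty(S^2)$.
\end{proof}

\begin{prop}\label{P:fields}
The space $\mathfrak{g}$ is dense in the space of smooth vector fields on $S^2$.
\end{prop}
\begin{proof}
The set $J=t_{ij}(S^2)$ is a compact interval in $(0,\infty)$. On it, $m$ has no zero and $\tau\mapsto 1/(1+\tau^2)$ is an embedding. By the Weierstrass theorem, $\mathcal{H}$ is dense in $C^\infty(J)$. Hence, for every polynomial $a$, the field $\ell_iX_{a(t_{ij})}=a'(t_{ij})\,\ell_iX_{t_{ij}}$ is a limit of infinitesimal twists.

Fix $i$, and let $E_i\subset C^\infty(S^2)$ be the closed linear subspace of functions $H$ such that $\ell_iX_H$ lies in the closure $\overline{\mathfrak{g}}$. By (\ref{E:bracket}), the space $E_i\,\omega_i$ contains
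$$a'(t_{ij})\,b'(t_{ik})\,dt_{ij}\wedge dt_{ik}$$
for all polynomials $a,b$ and all choices of $j,k$. By Lemma~\ref{L:forms}, it contains all $2$-forms with integral zero. It also contains $\omega_i$, as $X_1=0$. So $E_i=C^\infty(S^2)$.

The $\ell_i$ span the affine functions on $\R^3$. Therefore $\overline{\mathfrak{g}}$ contains $X_H$ and $x_\alpha X_H$ for every smooth $H$ and $\alpha=1,2,3$, and hence it contains
$$HX_{x_\alpha}=X_{x_\alpha H}-x_\alpha X_H.$$
The three fields $X_{x_\alpha}$ span every tangent plane of $S^2$, so every smooth vector field is a sum of fields of this form.
\end{proof}

\subsection{Diffeomorphisms}
Fix a closed ball $B\subset \R^d$ centred at $0$, with $d\ge 0$. Let $\mathcal{D}$ be the topological group of smooth families $(F_p)_{p\in B}$ in $\Diff^+(S^2)$. We view its elements, as well as the smooth families $V=(V_p)_{p\in B}$ of vector fields on $S^2$, as maps $B\times S^2\to \R^3$. We write $\exp V\in \mathcal{D}$ for the family of time-one maps. The next lemma is the convergence of Euler's method.

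\begin{lemm}\label{L:Euler}
Let $(\phi^s)_{s\in [0,1]}$ be a smooth path in $\mathcal{D}$ starting at the identity, generated by the time-dependent family of vector fields $V^s$. For $0\le a<N$, let $\gamma_{N,a}\in \mathcal{D}$ satisfy
$$\gamma_{N,a}=\id+\tfrac{1}{N}V^{a/N}+o(\tfrac1N)$$
in every $C^r$ norm, uniformly in $a$. Then $\gamma_{N,N-1}\circ\dots\circ\gamma_{N,0}$ tends to $\phi^1$ in $\mathcal{D}$.
\end{lemm}
\begin{proof}
The map $\gamma_{N,a}$ differs from $\phi^{(a+1)/N}(\phi^{a/N})^{-1}$ by $o(1/N)$ in every $C^r$ norm. The maps $\phi^{s'}(\phi^s)^{-1}$ are uniformly Lipschitz, so the $N$ errors add up to $o(1)$. This gives uniform convergence.

For the derivatives, let $\mathcal{D}$ act by composition on the manifold of $r$-jets of maps $B\times S^2\to S^2$. In this action, $\phi^s$ is again the flow of a smooth vector field, and the trajectories of the jets of the identity family fill a compact set. On a compact neighbourhood of this set, the error at each step is uniformly $o(1/N)$. The same estimate shows, by induction on $a$, that the approximate trajectories stay in this neighbourhood for large $N$, and that they converge uniformly.
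\end{proof}

\begin{proof}[End of the proof of Theorem~$\ref{T:dense}$]
The twists are real analytic diffeomorphisms of $S^2$ isotopic to the identity, so (2) is the case $d=0$ of (3). Let $\mathcal{G}\subset \mathcal{D}$ be the subgroup of restrictions to $B$ of real analytic families $(g_p)_{p\in \R^d}$ of elements of $G$. Its closure $\overline{\mathcal{G}}$ is a group, and we have to show that it is $\mathcal{D}$.

Let $\varphi_a=T_{ij,ah}$ and $\psi_b=T_{i'j',bh'}$ be two paths of twists, with derivatives $U$ and $W$ at $0$. The commutator $[\varphi_a,\psi_b]$ belongs to $G$, depends analytically on $(a,b)$, and is the identity when $ab=0$. Its Taylor expansion is thus
$$[\varphi_a,\psi_b]=\id+ab\,[U,W]+O\big(|ab|(|a|+|b|)\big).$$
If $c$ is a real polynomial on $\R^d$, the family $p\mapsto [\varphi_{c(p)/\sqrt N},\psi_{1/\sqrt N}]$ belongs to $\mathcal{G}$, and is equal to $\id+\frac{1}{N}c(p)[U,W]+O(N^{-3/2})$ in every $C^r$ norm on $B\times S^2$.

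Let $V$ be a finite sum of terms $c(p)[U,W]$. Composing the corresponding commutators, we get $\gamma_N\in \mathcal{G}$ with $\gamma_N=\id+\frac1N V+o(\frac1N)$. By Lemma~\ref{L:Euler}, $(\gamma_N)^N$ tends to $\exp V$, so $\exp V\in \overline{\mathcal{G}}$.

These sums are dense among all smooth families of vector fields. Indeed, we can approximate a family by a polynomial map $B\times S^2\to \R^3$, project it orthogonally to the tangent planes, and apply Proposition~\ref{P:fields} to the coefficient of each monomial in $p$. As $\exp$ is continuous, $\exp V\in \overline{\mathcal{G}}$ for every smooth family $V$.

Finally, any $(F_p)\in \mathcal{D}$ is the endpoint of a smooth path starting at the identity. Indeed, $(F_{sp})$ joins it to the constant family $F_0$, and $\Diff^+(S^2)$ is connected \cite{Sma}. If $V^s$ generates this path, Lemma~\ref{L:Euler}, applied to $\gamma_{N,a}=\exp(\frac1N V^{a/N})$, shows that $(F_p)\in \overline{\mathcal{G}}$.
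\end{proof}

\begin{proof}[Proof of Corollary~$\ref{C:approx}$]
Let $\sigma\in \Aut(Q)$ exchange $x_1$ and $x_2$. It reverses the orientation of $S^2$, and preserves $C$ and $P$. By Theorem~\ref{T:dense}, each $F_\alpha$ is approximated by $g_\alpha$ or by $\sigma g_\alpha$, with $g_\alpha\in G$. By Proposition~\ref{P:comm}, there is a real divisor $D$, invariant under $\sigma$, such that all the $g_\alpha$ lift to automorphisms of $X=Y_D$. The involution $\sigma$ lifts too.
\end{proof}

\section{The examples}\label{S:examples}

\subsection{Homoclinic tangencies}
We recall some terminology for a diffeomorphism of a real surface (see \cite{PT}). A saddle fixed point is \emph{area contracting} if the product of its eigenvalues has modulus $<1$. A \emph{quadratic homoclinic tangency} is a point near which an arc of its unstable manifold and an arc of its stable manifold are the graphs of two functions whose difference has a non-degenerate critical point with critical value $0$. In a smooth family of diffeomorphisms, the arcs and the critical point persist, and the critical value is a smooth function of the parameter, called the \emph{splitting function}. In a family with $d$ parameters, $d$ tangencies \emph{unfold non-degenerately} if their splitting functions form a local diffeomorphism to $\R^d$.

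A \emph{horseshoe} is a hyperbolic basic set which is a Cantor set. It has positive entropy, and finitely many points of each period. Two points $x,y$ are \emph{asymptotic} if $\mathrm{dist}(f^n(x),f^n(y))\to 0$ as $n\to +\infty$. A point is \emph{stable} if it is asymptotic to all points of one of its neighbourhoods, and a \emph{stable component} is a connected component of the open set of stable points.

We use the following two results.

\begin{known}[{Berger--Biebler \cite[Theorem C]{BB}}]\label{K:BB}
Let $(f_p)_{p\in \R^5}$ be a $C^2$ family of surface diffeomorphisms. Suppose that $f_0$ has an area contracting saddle with five different quadratic homoclinic tangencies, which unfold non-degenerately. Then there are parameters $p$, arbitrarily close to $0$, for which $f_p$ has a wandering stable component $W$ such that:
\begin{enumerate}
\item the limit set of the orbit of every point of $W$ contains a horseshoe;
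\item if $f_p$ is real analytic, then $W$ is the real trace of a wandering Fatou component of the complex extension of $f_p$, which is a stable component of this extension.
\end{enumerate}
\end{known}

\begin{known}[Newhouse \cite{New}, Robinson \cite{Rob}]\label{K:New}
Let $(f_s)$ be a smooth one-parameter family of surface diffeomorphisms. Suppose that $f_0$ has an area contracting saddle with a quadratic homoclinic tangency, which unfolds non-degenerately. Then there are parameters $s$, arbitrarily close to $0$, for which $f_s$ has infinitely many hyperbolic attracting cycles.
\end{known}

\subsection{A smooth model}
We identify $S^2$ with $\R^2\cup \{\infty\}$, and use the coordinates $(u,v)$ and $z=u+\sqrt{-1}\,v$ on $\R^2$. For $j=1,\dots,5$, put $a_j=(1+\frac{j}{6},0)$ and $b_j=(0,\frac{j}{6})$. We define $F_0$ on a disc slightly larger than the square $S=[-1,1]^2$, and on small discs centred at the $a_j$, by
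$$F_0(u,v)=\Big(2u,\frac{v}{8}\Big)\ \text{ near } S,\qquad F_0\big(a_j+(u,v)\big)=b_j+\Big(u^2-\frac{v}{4},\,u\Big).$$
This is an embedding of six disjoint closed discs, with Jacobian $1/4$.

By the disc theorem, $2F_0$ extends to a compactly supported diffeomorphism $\Psi$ of $\R^2$, given by the same formulas near the discs. The form $\Psi^*(du\wedge dv)-du\wedge dv$ has integral zero, and has compact support in the complement of the discs, which is connected. By Moser's argument \cite{Mos}, we may modify $\Psi$ on a compact subset of this complement so that it preserves area. Setting $F_0=\Psi/2$, we obtain an element of $\Diff^+(S^2)$ which has Jacobian $1/4$ on $\R^2$, and is equal to $z\mapsto z/2$ on $\{|z|\ge L\}$ for some $L>0$.

\begin{lemm}\label{L:source}
There is an open neighbourhood $\mathcal{U}$ of $F_0$ in $\Diff^+(S^2)$ such that, for every $g\in \mathcal{U}$, the map $g^{-1}$ has a hyperbolic attracting fixed point whose basin is dense in $S^2$.
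\end{lemm}
\begin{proof}
Let $\Delta=\{|z|\le L\}$ and $\Delta'=\{|z|\ge L\}\cup\{\infty\}$. In the coordinate $1/z$, the restriction of $F_0^{-1}$ to $\Delta'$ is the multiplication by $1/2$. If $g$ is $C^1$-close to $F_0$, then $g^{-1}$ is a contraction of $\Delta'$ into its interior, so $\Delta'$ lies in the basin of a hyperbolic attracting fixed point of $g^{-1}$. The complement of this basin is contained in $\bigcap_{n\ge 0}g^n(\Delta)$. Moreover, $g(\Delta)\subset \Delta$, and the Jacobian of $g$ on $\Delta$ is at most $1/2$. The intersection thus has area zero.
\end{proof}

Choose bump functions $\chi_1,\dots,\chi_5$ on $\R^2$, with $\chi_j=1$ near $b_j$, whose supports are disjoint from each other and from $F_0(S)=[-2,2]\times [-\frac18,\frac18]$. For $p\in \R^5$, put
$$F_p=\exp\Big(\sum_{j=1}^5 p_j\chi_j\frac{\partial}{\partial u}\Big)\circ F_0.$$
We restrict $p$ to a small closed ball $B$ centred at $0$, so that $F_p\in \mathcal{U}$.

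We have $F_p=F_0$ on $S$. So the origin is an area contracting saddle of $F_p$, whose stable manifold contains $\{0\}\times [-1,1]$ and whose unstable manifold contains $[-2,2]\times\{0\}$. The image under $F_p$ of a short piece of this last segment around $a_j$ is an arc of the parabola
$$u=\Big(v-\frac{j}{6}\Big)^2+p_j.$$
Hence $b_1,\dots,b_5$ are quadratic homoclinic tangencies of $F_0$, with splitting functions $p_1,\dots,p_5$. They belong to five different orbits, since they lie in the interior of the fundamental domain $\{0\}\times (\frac18,1]$ of a branch of the stable manifold.

\subsection{Proof of the second theorem}

\begin{proof}[Proof of Theorem~$\ref{T:wander}$]
By Theorem~\ref{T:dense}(3), there is a real analytic family $(g_p)_{p\in \R^5}$ of elements of $G$ which is as close as we wish to $(F_p)$ on $B\times S^2$. In particular, we may assume that $g_p\in \mathcal{U}$ for all $p\in B$.

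The saddle and compact arcs of its invariant manifolds, viewed as smooth families parametrised by $p$, depend continuously on the family of diffeomorphisms. So the five splitting functions of $(g_p)$ form a smooth map $\mu\colon B\to \R^5$ which is $C^1$-close to the identity. There is thus a point $p^0$ in the interior of $B$ such that $\mu(p^0)=0$ and $\mu$ is a local diffeomorphism at $p^0$. The map $g_{p^0}$ has an area contracting saddle with five quadratic homoclinic tangencies. They are close to the $b_j$, hence on different orbits, and they unfold non-degenerately.

\smallskip
(1) We apply Theorem~\ref{K:BB} to the family $(g_{p^0+p})$, and obtain a parameter $p\in B$ such that $g_p$ has a stable component $W\subset S^2$ as in that theorem. By Theorem~\ref{T:dense}(1), $g_p$ lifts to an automorphism $f$ of a rational surface $X=Y_D$. The restriction of $f$ to $X(\R)=S^2$ is $g_p$, which has a horseshoe, so $f$ has positive entropy.

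The surface $X$ is a complexification of $S^2$, and $f$ is a complex extension of $g_p$. By Theorem~\ref{K:BB}(2), the set $W$ is contained in a component $\Omega$ of $\Fat^+(f)$, and a point $x\in W$ is asymptotic to all points of a neighbourhood of $x$ in $X$. These two facts concern only orbits that converge to $S^2$, and we check that they force $\Omega$ to be wandering in the whole of $X$.

Every limit of a subsequence of $(f^n|_\Omega)$ is constant near $x$, and hence constant on $\Omega$. By normality, any two points of $\Omega$ are therefore asymptotic. Suppose that $f^r(\Omega)=\Omega$ for some $r\ge 1$. Then $x$ and $f^r(x)$ are asymptotic, so $f^r$ is the identity on the limit set of the orbit of $x$. This is impossible, as this set contains a horseshoe. Since $f$ permutes the components of $\Fat^+(f)$, the components $f^n(\Omega)$, for $n\in \mathbb{Z}$, are pairwise distinct.

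We turn to the two-sided Fatou set. By Lemma~\ref{L:source}, the open set $W\subset S^2$ contains a point $y$ whose orbit under $g_p^{-1}$ converges to a hyperbolic attracting fixed point $o$. The differential of $f^{-1}$ at $o$ is the complexification of that of $g_p^{-1}$, so $o$ is also attracting for $f^{-1}$ in $X$. Its basin is open, contains $y$, and is contained in $\Fat^+(f^{-1})$. Hence $y\in \Fat(f)$. The component of $\Fat(f)$ containing $y$ lies in $\Omega$, so it is wandering too.

\smallskip
(2) Fix a small $\varepsilon>0$, and consider, for $s$ near $0$, the parameter
$$p(s)=\mu^{-1}(s,-\varepsilon,-\varepsilon,-\varepsilon,-\varepsilon).$$
The family $(g_{p(s)})$ unfolds the tangency near $b_1$ non-degenerately. Each of its members has a transverse homoclinic point near $b_2$, and thus has positive entropy. By Theorem~\ref{K:New}, some $g_{p(s)}$ has infinitely many hyperbolic attracting cycles in $S^2$. By Theorem~\ref{T:dense}(1), it lifts to an automorphism $f'$ of a rational surface $X'=Y_{D'}$, again of positive entropy. A real cycle has the same multipliers for $f'$ as for $g_{p(s)}$, so all these cycles are attracting in $X'$.
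\end{proof}

\end{document}
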